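\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Husimi distributions in pinched negative curvature]{Horocycles and concentration of Husimi distributions of eigenfunctions in pinched negative curvature}
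\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed manifold of any dimension with strictly $1/4$-pinched negative curvature. We show that the support of every weak* limit of Husimi distributions of Laplace eigenfunctions, that is, of every semiclassical measure, contains a horocycle. More precisely, a closed invariant set without horocycles carries at most a fraction $1-c_0$ of the mass, where $c_0>0$ depends only on $M$. As a corollary, the $L^2$ mass of all normalized eigenfunctions is bounded from below on any neighborhood of the codimension two skeleton of a triangulation. In dimensions three and higher, results of this type were known for real and complex hyperbolic manifolds. The proof rests on a bilinear normal form for the distance function at the Ehrenfest time and on an uncertainty principle for non-conformally expanded sets.
\end{abstract}

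\maketitle
\tableofcontents

\section{Statement of main results}

This article concerns the sets in phase space on which Husimi distributions of Laplace eigenfunctions can concentrate. On a general real analytic manifold, Chang and Rabinowitz \cite{CR} obtained $L^p$ bounds for these distributions that are attained by Gaussian beams. They also asked how the marginals of the distributions on the base manifold reflect the concentration of eigenfunctions. In negative curvature no concentration at all is expected \cite{RS}, but uniform lower bounds for the mass on thin sets have been available only on surfaces and on certain locally symmetric spaces. We prove such bounds in variable curvature and in every dimension, both in phase space (Theorem~\ref{th:main}) and for the marginals (Theorems~\ref{th:skeleton} and~\ref{th:perturb}).

We first give the precise statements; earlier work is discussed in Section~\ref{sec:comp}. Let $(M,g)$ be a closed, connected, smooth Riemannian manifold of dimension $m=n+1\ge2$. We assume that its sectional curvatures satisfy
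\begin{equation}\label{eq:pinch}
-\beta^2\le \sec\le-1\qquad\text{for some }1\le\beta<2 .
\end{equation}
Up to scaling, this is strict $1/4$-pinching. Let $G^t$ be the geodesic flow on $SM\cong S^*M$, let $\pi\colon SM\to M$ be the projection, and let $\iota v=-v$.

Consider eigenfunctions
\[
-\Delta\varphi_\lambda=\lambda^2\varphi_\lambda,\qquad \|\varphi_\lambda\|_{L^2(M)}=1 .
\]
When $g$ is real analytic, $\varphi_\lambda$ extends holomorphically to a Grauert tube $M_\tau$, whose boundary is identified with $SM$. The \emph{Husimi distributions} are the probability densities $|\varphi_\lambda^\C|^2/\|\varphi_\lambda^\C\|^2_{L^2(\partial M_\tau)}$. Their weak* limits as $\lambda\to\infty$ are the \emph{semiclassical measures} \cite{Ze}. These measures are also defined for smooth metrics (Section~\ref{sec:measures}), and we state the results in that generality.

\begin{Def}\label{def:horo}
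A \emph{circle of radius $r$} is a curve $\theta\mapsto G^r(v\cos\theta+w\sin\theta)$ in $SM$, where $v,w\in T_xM$ are orthonormal. Lengths along a circle are measured after projecting to $M$. A \emph{horocycle} is a curve $c$ or $\iota\circ c$, where $c\colon\R\to SM$ is a locally uniform limit of circles, parametrized by length, whose radii tend to infinity.
\end{Def}

A horocycle is a complete smooth curve in a strong unstable or strong stable manifold. In constant curvature the definition gives the classical horocycles (Section~\ref{sec:perturb}).

\begin{Th}[Concentration requires a horocycle]\label{th:main}
Assume \eqref{eq:pinch}. There is $c_0=c_0(M,g)>0$ with the following property. Every compact $G^t$-invariant set $K\subset SM$ that contains no horocycle has an open neighborhood $V$ such that
\[
\mu(V)\le1-c_0\qquad\text{for every semiclassical measure }\mu .
\]
In particular, the support of every semiclassical measure contains a horocycle.
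\end{Th}

Nothing is assumed about the entropy, pressure or Hausdorff dimension of $K$. For example, the theorem applies to every horseshoe, and it shows that $\supp\mu$ has topological dimension at least two.

\begin{Cor}[Lower bounds in phase space]\label{cor:U}
Assume \eqref{eq:pinch}. Let $U\subset SM$ be open, and suppose that every horocycle meets $\bigcup_tG^tU$. Then there is $c_U>0$ such that $\mu(U)\ge c_U$ for every semiclassical measure $\mu$.
\end{Cor}

We next turn to the marginals. For sets lying over the base, the hypothesis of Corollary~\ref{cor:U} follows from a topological condition that does not involve the metric.

\begin{Th}[Lower bounds near the codimension two skeleton]\label{th:skeleton}
Assume \eqref{eq:pinch}. Let $\Omega\subset M$ be an open set whose complement can be deformed, within $M$, into an embedded finite graph. Then there is $c_\Omega>0$ such that
\begin{equation}\label{eq:control}
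\|\varphi_\lambda\|_{L^2(\Omega)}\ge c_\Omega\qquad\text{for all normalized eigenfunctions }\varphi_\lambda .
\end{equation}
This applies to every neighborhood of the $(m-2)$-skeleton of any triangulation of $M$.
\end{Th}

Such neighborhoods can have arbitrarily small volume, and in general they miss closed geodesics. In dimension three, $\Omega$ can be an arbitrarily thin tube around the core graph of one handlebody of a Heegaard splitting. Close to suitable hyperbolic metrics, a small ball is enough.

\begin{Th}[Lower bounds on balls]\label{th:perturb}
Let $(M,g_0)$ be a closed oriented hyperbolic manifold with no proper closed immersed totally geodesic submanifold of dimension at least two. Let $\Omega\subset M$ be open and nonempty. Then \eqref{eq:control} holds for every metric in a $C^\infty$ neighborhood of $g_0$.
\end{Th}

The neighborhood depends on $\Omega$. Many hyperbolic three-manifolds satisfy the hypothesis; see \cite{KM}.

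The last result is the harmonic analysis behind Theorem~\ref{th:main}. Let $\omega\colon(0,1]\to(0,\infty)$ satisfy $\omega(\theta)\to0$ as $\theta\to0$, and let $B(r)\subset\R^n$ be the ball of radius $r$ about the origin. We call a closed set $Y\subset\R^n$ \emph{$\omega$-sparse up to scale $r_*$} if every ball $B$ of radius $r\in[1,r_*]$ admits a unit vector $e$ such that
\begin{equation}\label{eq:sparse}
|v\cdot e|\;\big|\mathfrak l\cap B\cap(Y+B(\theta r))\big|\le\omega(\theta)\,r
\end{equation}
for all $\theta\in[1/r,1]$ and all lines $\mathfrak l$, where $v$ is the unit direction of $\mathfrak l$. The vector $e$ may change from ball to ball, and nothing is required of lines orthogonal to it.

\begin{Th}[Uncertainty principle with varying directions]\label{th:up}
There is $C_0=C_0(n)$ such that for every $\omega$ and every $\ell\ge1$ there are $r_*$ and $C$ with the following property. Let $H,Z\subset\R^n$ be measurable. Suppose that every segment of length $\ell$ starting outside $Z$ contains the center of a ball of radius $3$ lying in $H$. If $f\in L^2(\R^n)$ and $\supp\hat f$ is $\omega$-sparse up to scale $r_*$, then
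\[
\|f\|_{L^2(\R^n)}\le C\|f\|_{L^2(H)}+C_0\|f\|_{L^2(Z+B(1))}.
\]
\end{Th}

\begin{Rem}
We do not prove that $\supp\mu=SM$ for every metric satisfying \eqref{eq:pinch}. Theorem~\ref{th:main} gives this conclusion whenever the flow orbit of each horocycle is dense, which is a purely classical condition. The condition fails if $M$ has a proper closed totally geodesic submanifold of dimension at least two. We also do not treat curvature outside the range \eqref{eq:pinch}. The bound $\beta<2$ is used in Lemma~\ref{lem:chart}, Proposition~\ref{prop:normal} and Proposition~\ref{prop:fup}.
\end{Rem}

\subsection{Comparison to prior results}\label{sec:comp}

\subsubsection{Supports of semiclassical measures}
On Anosov manifolds of any dimension, Anantharaman \cite{An} and Anantharaman--Nonnenmacher \cite{AN} bounded the entropy of $\mu$ from below. Such bounds exclude only supports of small entropy. Full support was proved by Dyatlov--Jin \cite{DJ} on hyperbolic surfaces and by Dyatlov--Jin--Nonnenmacher \cite{DJN} on Anosov surfaces; see the survey \cite{No}.

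The closest results in higher dimensions are those of Athreya--Dyatlov--Miller \cite{ADM} on complex hyperbolic manifolds and Kim--Miller \cite{KM} on real hyperbolic manifolds. They show that $\supp\mu$ contains an orbit of a unipotent flow, and they identify its closure by Ratner theory. Theorem~\ref{th:main} extends the analytic part of \cite{KM} to all strictly $1/4$-pinched metrics and adds a mass bound that is uniform in $K$. We know of no earlier result of this kind for a fixed metric of variable curvature in dimension $m\ge3$, apart from the complex hyperbolic case. For quantum cat maps, the examples of Kelmer \cite{Ke} show that hyperbolicity alone does not force full support; see also \cite{DJe}.

\subsubsection{Fractal uncertainty principles}
The works \cite{DJ,DJN,ADM} use the one-dimensional uncertainty principle of Bourgain--Dyatlov \cite{BD}. The work \cite{KM} uses its extension by Cohen \cite{Co}, which builds on Han--Schlag \cite{HS}. Cohen's theorem requires one of the two sets to have round holes along every line and at every scale. In variable curvature the holes are ellipsoids of unbounded eccentricity, whose axes depend on position and scale, so that theorem does not apply. A discrete anisotropic model in the plane is treated in \cite{JZZ}.

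We prove Theorem~\ref{th:up} by combining Cohen's multiplier theorem with the mechanism of Beurling's gap theorem \cite[Chapter~VII]{Ko}. The latter needs decay in only one direction and along only a lacunary set of scales. The use of frequency-shifted multipliers to pass from decay to an $L^2$ estimate comes from \cite{BD}.

\subsubsection{Propagation up to the Ehrenfest time}
In place of an exotic pseudodifferential calculus, we use a Hadamard parametrix on the universal cover, as in B\'erard \cite{Be}. We stop each geodesic a bounded time before its own Ehrenfest time. Orbit-dependent Ehrenfest times appear in \cite{Ri,DJN}, and an almost orthogonal decomposition of the propagator appears in \cite{DJN}. Our charts are a finite-time version of nonstationary linearization \cite{GK}.

The main geometric point is that, under \eqref{eq:pinch}, the distance function is bilinear in these charts up to an error $o(\lambda^{-1})$. Each branch of the parametrix is therefore an anisotropic Fourier transform. Only boundedly many steps of the flow are tested at each end of the branch, so no logarithmic loss arises.

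\subsection{Organization of the paper}
Section~\ref{sec:background} fixes notation and states two quoted results. Section~\ref{sec:geometry} contains the normal form and the properties of sets without horocycles. The uncertainty principles are proved in Section~\ref{sec:up}, Theorem~\ref{th:main} in Section~\ref{sec:main}, and the applications in Section~\ref{sec:apps}.

\section{Background}\label{sec:background}

Write $M=\Gamma\backslash\tM$, and let $d$ be the distance on $\tM$. Derivatives on $\tM$ are taken in normal coordinates. Constants $c,C$ depend only on $(M,g)$ unless stated otherwise, and $a\asymp b$ means $ca\le b\le Ca$.

\subsection{Semiclassical measures}\label{sec:measures}
Put $h=\lambda^{-1}$, and let $\Op_h$ be a standard quantization with properly supported kernels. A semiclassical measure is a measure $\mu$ such that
\[
\langle\Op_h(a)\varphi_\lambda,\varphi_\lambda\rangle\to\int a\,d\mu\qquad\text{for all }a\in C_c^\infty(T^*M)
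\]
along some sequence with $\lambda\to\infty$. It is a $G^t$-invariant probability measure on $SM$, and $\pi_*\mu$ is the weak* limit of $|\varphi_\lambda|^2dx$; see \cite[Chapter~5]{Zw}.

\subsection{Jacobi fields and Fermi coordinates}
Fix a unit speed geodesic in $\tM$ and a parallel normal frame. The curvature operator satisfies $-\beta^2\le\cR(u)\le-1$. Let $J(r,u)$ solve $\partial_u^2J+\cR J=0$ with $J(r,r)=0$ and $\partial_uJ(r,r)=I$. By Rauch comparison, for $1\le u\le u'$ and $z\in\R^n$,
\begin{equation}\label{eq:rauch}
e^{u'-u}|J(0,u)z|\le|J(0,u')z|\le Ce^{\beta(u'-u)}|J(0,u)z| .
\end{equation}
The first inequality holds for all $0<u\le u'$. We also have $|\partial_uJ(0,u)z|\le C|J(0,u)z|$ for $u\ge1$, and $\|J(r,u)\|+\|\partial_uJ(r,u)\|\le Ce^{\beta(u-r)}$ for $r\le u$. The Lipschitz constant of $G^t$ is at most $Ce^{\beta|t|}$.

If the geodesic runs from $y$ at time $0$ to $x$ at time $T$, set
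\[
S(x,y)=J(0,T),\qquad\Theta(x,y)=\det S(x,y).
\]
Exchanging $x$ and $y$ transposes $S$. The function $\Theta$ is the volume density in polar coordinates. The mixed Hessian of $d(x,y)$ is $-S^{-1}$ on the normal spaces and vanishes in the direction of the geodesic.

In Fermi coordinates $(u,z)$, the graph of $z(u)$ has length $\cL(z)=\int L(u,z,z')\,du$. With the notation $[z]=|z|+|z'|$,
\[
L=1+\tfrac12\big(|z'|^2-\langle\cR z,z\rangle\big)+O([z]^3),\qquad L(u,0,z')=\sqrt{1+|z'|^2}.
\]
The graph is a geodesic if and only if
\begin{equation}\label{eq:geod}
z''+\cR z=\mathcal N(u,z,z'),
\end{equation}
where $\mathcal N$ vanishes to second order at $[z]=0$. For $[z]\le1$, all derivatives of $L$ and $\mathcal N$ are bounded uniformly in the geodesic.

\begin{Lemma}\label{lem:smooth}
Fix $\eps>0$. On the set $d(x,y)\ge\eps$, consider the function $d(x,y)$ and the unit tangent vector to $[x,y]$ at distance $r\in[0,d(x,y)]$ from $x$. Their derivatives of each positive order in $(x,y,r)$ are uniformly bounded.
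\end{Lemma}

\begin{proof}
For bounded $d$ this follows from compactness of $M$. Otherwise use \eqref{eq:geod} along a reference geodesic of length $T$, reparametrized near its ends so that nearby end points lie over $u=0$ and $u=T$. If $z''+\cR z=F$, then $|z|''\ge|z|-|F|$. By the maximum principle, the Dirichlet problem for this equation is solvable with bounds independent of $T$ in the norm
\[
\sup_u\,\big(e^{-u/2}+e^{-(T-u)/2}\big)^{-1}[z](u).
\]
By the implicit function theorem, the solution of \eqref{eq:geod} depends smoothly on the end points, with all derivatives uniformly bounded in this norm. The weight is integrable uniformly in $T$, so the derivatives of arc length are uniformly bounded as well.
\end{proof}

\subsection{A local parametrix and a multiplier theorem}
The first quoted result comes from applying a smoothed spectral projector to $\varphi_\lambda$. We take its complex conjugate if necessary to fix the sign of the phase.

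\begin{Lemma}[{\cite[Lemma~5.1.3]{So}}]\label{lem:sogge}
There are $\eps>0$ and a function $a_0(x,y;h)$ with the following properties. It is supported where $d(x,y)$ lies between $\eps$ and half the injectivity radius, its derivatives are bounded uniformly in $h$, and
\[
\varphi_\lambda(x)=h^{-n/2}\int e^{id(x,y)/h}a_0(x,y;h)\varphi_\lambda(y)\,dy+O_{L^2}(h^\infty).
\]
\end{Lemma}

\begin{Th}[{Cohen \cite[Theorem~1.4]{Co}}]\label{th:cohen}
Let $w\colon\R^n\to[0,\infty)$ vanish on $B(2)$ and satisfy $|D^jw(\xi)|\le C_1\langle\xi\rangle^{1-j}$ for $0\le j\le3$. Suppose that
\begin{equation}\label{eq:growth}
\int_0^\infty\Big(\sup_{|\xi|=r}\int_{1/2}^2w(s\xi)\,ds\Big)\frac{dr}{1+r^2}\le C_1 .
\end{equation}
Then there is $\mathsf G\in L^2(\R^n)$, with Fourier transform supported in $B(1)$, such that $|\mathsf G|\ge\frac12$ on $B(c_1)$ and $|\mathsf G|\le c_1^{-1}e^{-c_1w}$ on $\R^n$. The constant $c_1\in(0,1)$ depends only on $n$ and $C_1$.
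\end{Th}

\section{Proof of the normal form and geometry of large spheres}\label{sec:geometry}

\subsection{Linearizing charts}
Let $y_0\in\tM$, let $v\in S_{y_0}\tM$, and let $T\ge1$. Put $x_0=\exp_{y_0}(Tv)$ and $S=S(x_0,y_0)$. For $p\in\R^n\cong v^\perp$, let $\gamma_p$ be the unit speed geodesic that leaves $y_0$ in the direction of $v+S^{-1}p$.

\begin{Lemma}\label{lem:chart}
There is $\eps_0>0$ such that for $|p|\le\eps_0$, the geodesic $\gamma_p$ is the graph of a function $P=P^0+P^1$ on $[0,T+1]$, where $P^0(u)=J(0,u)S^{-1}p$ and
\begin{equation}\label{eq:P}
[\partial_p^\alpha P](u)\le C_\alpha e^{-(T-u)},\qquad[P^1](u)\le C|p|^2e^{-2(T-u)} .
\end{equation}
The map $(t,p)\mapsto\gamma_p(T+t)$, for $|t|,|p|\le\eps_0$, is a chart at $x_0$. All derivatives of this chart, of its inverse and of $(t,p)\mapsto\dot\gamma_p(T+t)$ are bounded independently of $y_0,v,T$.
\end{Lemma}

\begin{proof}
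By variation of constants, \eqref{eq:geod} becomes
\[
P(u)=P^0(u)+\int_0^uJ(r,u)\,\mathcal N(r,P,P')\,dr .
\]
For $j=1,2$, let $\mathfrak B_j$ be the space with norm $\sup_ue^{j(T-u)}[z](u)$. By \eqref{eq:rauch}, the map $p\mapsto P^0$ is bounded into $\mathfrak B_1$. Since $\mathcal N$ vanishes to second order and
\[
\int_0^ue^{\beta(u-r)}e^{-2(T-r)}\,dr\le\frac{e^{-2(T-u)}}{2-\beta},
\]
the integral term is a smooth map from a ball in $\mathfrak B_1$ to $\mathfrak B_2\subset\mathfrak B_1$. It vanishes to second order at the origin, and its derivatives are bounded independently of $T$. The implicit function theorem gives \eqref{eq:P}.

In particular $P(T)=p+O(|p|^2)$. The length of $\gamma_p$ over $[0,u]$ is $u+\int_0^uO([P]^2)$, which has uniformly bounded derivatives by \eqref{eq:P}. The assertions about the chart follow.
\end{proof}

Exchanging $x_0$ and $y_0$, and keeping the same parallel frame, gives a chart $(t',q)$ at $y_0$. By construction,
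\[
d(x,y_0)=T+t,\qquad d(x_0,y)=T+t'.
\]

\subsection{The distance function is bilinear}

\begin{Prop}\label{prop:normal}
Fix $\beta'\in(\beta,2)$. After decreasing $\eps_0$, we have in the above charts
\begin{equation}\label{eq:normal}
d(x,y)=T+t+t'-\langle S^{-1}p,q\rangle+E(x,y),\qquad|\partial^\alpha E|\le C_\alpha e^{-\beta'T}.
\end{equation}
Moreover, there is $T_0$ such that for $T\ge T_0$ we have $\|S(x,y)\|\asymp\|S\|$ on these charts, and $\log\big(\Theta(x,y)/\Theta(x_0,y_0)\big)$ is uniformly bounded with all its derivatives.
\end{Prop}

\begin{proof}
Let $F=d(x,y)-d(x,y_0)-d(x_0,y)+d(x_0,y_0)$. We first show that
\begin{equation}\label{eq:F}
F=-\langle S^{-1}p,q\rangle+O(Te^{-2T}).
\end{equation}
Move $x$ along its geodesic from $y_0$. The derivative of $F$ is then $\cos\vartheta-1$, where $\vartheta=O(e^{-T})$ is the angle at $x$ between the geodesics to $y$ and to $y_0$. The same applies to $y$. We may therefore assume that $x$ lies over $u=T$ and $y$ lies over $u=0$.

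Let $P=P^0+P^1$ be the graph from $y_0$ to $x$, and let $Q=Q^0+Q^1$ be the graph from $y$ to $x_0$. Then $P(0)=P^0(0)=0$, $Q(T)=Q^0(T)=0$ and $Q^0(0)=q$. By Lemma~\ref{lem:chart},
\begin{equation}\label{eq:PQ}
[P][Q]\le Ce^{-T},\qquad[P^1][Q^1]\le Ce^{-2T}\qquad\text{on }[0,T].
\end{equation}

The graph of $P+Q$ joins $y$ to $x$. On variations vanishing at both ends, the first variation $\cL'(P+Q)$ equals $\cL'(P+Q)-\cL'(P)-\cL'(Q)+\cL'(0)$. Its norm as a functional on $H^1_0$ is thus at most $C\|[P][Q]\|_{L^2}$. The Lagrangian $L$ is uniformly convex in $(z,z')$ near the origin, because $-\cR\ge1$. Hence
\[
d(x,y)=\cL(P+Q)+O(Te^{-2T}).
\]

Let $I(z_1,z_2)=\int_0^T(\langle z_1',z_2'\rangle-\langle\cR z_1,z_2\rangle)\,du$ be the index form. We integrate the pointwise identity
\[
L''(\sigma P+\sigma'Q)=L''(\sigma P)+L''(\sigma'Q)-L''(0)+O([P][Q]),
\]
evaluated on $(P,Q)$, over $\sigma,\sigma'\in[0,1]$ and $u\in[0,T]$. Here primes on $L$ denote derivatives in $(z,z')$. Since $\cL'(0)=0$, this gives
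\[
F=\cL'(P)Q+\cL'(Q)P-I(P,Q)+O(Te^{-2T}).
\]
As $P$ is a geodesic and $P^0$ is a Jacobi field, both $\cL'(P)Q$ and $I(P^0,Q)$ reduce to boundary terms at $u=0$:
\[
\cL'(P)Q=-\frac{\langle S^{-1}p,Q(0)\rangle}{\sqrt{1+|S^{-1}p|^2}}=I(P^0,Q)+O(e^{-3T}).
\]
Likewise $\cL'(Q)P=I(P,Q^0)+O(e^{-3T})$. Finally,
\[
I(P^0,Q)+I(P,Q^0)-I(P,Q)=I(P^0,Q^0)-I(P^1,Q^1).
\]
Here $I(P^0,Q^0)=-\langle S^{-1}p,q\rangle$, and $I(P^1,Q^1)=O(Te^{-2T})$ by \eqref{eq:PQ}. This proves \eqref{eq:F}.

All derivatives of $E$ are uniformly bounded by Lemmas~\ref{lem:smooth} and~\ref{lem:chart}. Interpolating between these bounds and \eqref{eq:F} on a smaller ball gives \eqref{eq:normal}.

Since $\|S\|\le Ce^{\beta T}$, we have $\|S\|\,\partial^\alpha E\to0$ as $T\to\infty$. Let $\mathsf H$ be the mixed Hessian of $d$ in our charts. It follows that $(\|S\|\oplus S)\,\mathsf H=-(0\oplus I)+o(1)$ in every $C^k$. The $n$-th singular value of $\mathsf H$ is therefore comparable to $\|S\|^{-1}$. Also, $\Theta(x_0,y_0)\Lambda^n\mathsf H$ tends in every $C^k$ to a constant matrix of norm one. In the Riemannian norms, the $n$-th singular value of $\mathsf H$ is $\|S(x,y)\|^{-1}$, and the norm of the rank one matrix $\Lambda^n\mathsf H$ is $\Theta(x,y)^{-1}$. The last assertions follow.
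\end{proof}

\subsection{Ellipsoids and sets without horocycles}
For $j\ge0$, let $|z|_{p,j}=|A_j(p)z|$ be the length of the derivative of $p\mapsto\gamma_p(T+j)$ in the direction $z$, where $A_j(p)$ is an invertible matrix. Put
\[
\cE_j(p,s)=\{p':|p'-p|_{p,j}\le s\}.
\]

\begin{Lemma}\label{lem:levels}
There is $\eps_1>0$ such that the following hold for $|p|\le\eps_0/2$ and $0\le i\le j$.
\begin{enumerate}
\item[(a)] $|z|_{p,0}\asymp|z|$ and $e^{j-i}|z|_{p,i}\le|z|_{p,j}\le Ce^{\beta(j-i)}|z|_{p,i}$.
\item[(b)] For $p'\in\cE_j(p,\eps_1)$ we have $|z|_{p',j}\asymp|z|_{p,j}$. On this ellipsoid, the map $p'\mapsto\dot\gamma_{p'}(T+j)$ is $C$-Lipschitz for the norm $|\cdot|_{p,j}$.
\item[(c)] This map sends each segment in $\cE_j(p,\eps_1)$ to an arc of a circle of radius $T+j$. The arc has length at most one, and the speed along it is comparable to the speed in the norm $|\cdot|_{p,j}$.
\end{enumerate}
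\end{Lemma}

\begin{proof}
Part (a) follows from \eqref{eq:rauch} and Lemma~\ref{lem:chart}. The variable $S^{-1}p$ is a gnomonic coordinate on the sphere $S_{y_0}\tM$, so segments correspond to arcs of great circles. Apply Lemma~\ref{lem:chart} again, now along $\gamma_p$ and with length $T+j$. The new coordinate of $\gamma_{p'}$ is obtained by a projective change of variables. Up to an isometry, it is
\[
\frac{A_j(p)(p'-p)}{1+l(p'-p)},
\]
where $l$ is linear and $|l(z)|\le C|z|\le C|z|_{p,j}$. Parts (b) and (c) follow if $\eps_1$ is small.
\end{proof}

\begin{Lemma}\label{lem:null}
Let $K\subset SM$ be compact and invariant, and suppose that it contains no horocycle. There are $T_K\ge1$ and a nondecreasing function $\omega_K$, with $\omega_K(\theta)\to0$ as $\theta\to0$, that have the following property. On any arc of length at most one in a circle of radius at least $T_K$, the points within distance $\theta$ of $K$ have total length at most $\omega_K(\theta)$. The same holds for $\iota K$.
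\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:chart} there is $\eps_*>0$ such that, on arcs of length at most $\eps_*$ in circles of radius at least one, the speed with respect to the angle varies by at most a factor $C$.

We claim that for some $\delta>0$ and $T_K$, every arc of length $\eps_*$ in a circle of radius at least $T_K$ has a subarc of length $\delta$ at distance at least $\delta$ from $K$. Otherwise there are arcs of length $\eps_*$, in circles of radius at least $k$, that lie within $C/k$ of $K$. Apply $G^t$ with $t=(\log k)/4$. The lengths of the resulting arcs tend to infinity and their distances from $K$ tend uniformly to zero. By the Arzel\`a--Ascoli theorem, $K$ contains a horocycle. This proves the claim.

Now let $\mathfrak a$ be an arc of length $l\le\eps_*$ in a circle of radius at least $T_K$. Flow it forward until it has length $\eps_*$, which takes time at most $\log(\eps_*/l)$. Pull back the subarc given by the claim. By the distortion bound, we find $N_0$ and $c>0$, depending on $K$, such that one of the $N_0$ equal parts of $\mathfrak a$ has distance at least $cl^\beta$ from $K$. Repeat on the other parts. After $k$ steps, all but a fraction $(1-1/N_0)^k$ of the arc is at a definite distance from $K$, depending on $k$. This gives $\omega_K$. The set $\iota K$ satisfies the same hypotheses.
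\end{proof}

\section{Proofs of the uncertainty principles}\label{sec:up}

\subsection{Proof of Theorem~\ref{th:up}}
We start with a finite version of Beurling's gap theorem. Let $\varpi\in(0,1)$ be the infimum over $(0,\frac12]$ of the harmonic measure of $[-1,0]$ in the slit unit disc.

\begin{Lemma}\label{lem:beurling}
Let $0<\alpha\le1$ and $r_0\ge2/\alpha$, and let $r_{k-1}\le\varpi r_k/4$ for $1\le k\le N$. Let $\Phi$ be a function on $\R$ with values in a Hilbert space. Suppose that there are entire functions $\Phi_k$ with
\[
\|\Phi_k(z)\|\le e^{r_k|\operatorname{Im}z|},\qquad\sup_{\R}\|\Phi-\Phi_k\|\le e^{-\alpha r_k}\qquad(1\le k\le N).
\]
If $\|\Phi\|\le e^{-\alpha r_N}$ on $[-1,1]$, then $\|\Phi(t)\|\le e^{-\alpha r_0}$ for $|t|\le1+N\varpi\alpha/4$.
\end{Lemma}

\begin{proof}
Suppose that $\|\Phi\|\le e^{-\alpha r_k}$ on $[-b,b]$, where $b\ge1$. Put $s=\varpi\alpha/2$. The subharmonic function $\log\|\Phi_k\|$ is at most $\log2-\alpha r_k$ on $[b-s,b]$ and at most $sr_k$ on the disc of radius $s$ about $b$. By the two constants theorem, it is at most $\log2-\varpi\alpha r_k/2$ on $[b,b+s/2]$. On this interval,
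\[
\|\Phi\|\le3e^{-\varpi\alpha r_k/2}\le3e^{-2\alpha r_{k-1}}\le e^{-\alpha r_{k-1}} .
\]
The same argument applies at $-b$. Now descend from $k=N$ to $k=1$.
\end{proof}

\emph{Parameters.} Theorem~\ref{th:cohen} will be applied with $C_1$ depending only on $n$, so $c_1$ also depends only on $n$. Choose, in this order,
\begin{gather*}
\Lambda=\frac{4\ell}{\varpi c_1},\qquad\theta\in(0,\tfrac12)\ \text{ with }\ \Lambda^3\omega\Big(\frac{\theta}{2\Lambda}\Big)\le1,\\
a=\frac{\theta^3}{\Lambda^2},\qquad N=\Big\lceil\frac\Lambda a\Big\rceil,\qquad\alpha=c_1a .
\end{gather*}
Then $Na\le2\Lambda$ and $N\varpi\alpha/4\ge\ell$. Let $r_0\ge\max(8,1/\theta,2/\alpha)$ be a large number, to be fixed at the end. Put $Y=\supp\hat f$.

\emph{Choice of a direction.} Fix $\eta\in\R^n$ and consider the scales $r=r_0(8\Lambda)^i$ for $1\le i\le N_1$. To each of them, \eqref{eq:sparse} associates a unit vector for the ball of radius $2\Lambda r$ about $\eta$. Take $N_1$ large in terms of $N$, $\Lambda$ and $n$. By the pigeonhole principle, there are $N$ of these scales $r_1<\dots<r_N$ whose vectors $e_k$ lie within $1/(8\Lambda)$ of a single unit vector $e$. We set $r_*=2\Lambda r_0(8\Lambda)^{N_1}$.

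\emph{The multiplier.} Define $w=w_0+\sum_{k=1}^N(w_k'+w_k'')$ as follows.
\begin{itemize}
\item The function $w_0\ge0$ is fixed, smooth and radial. It vanishes on $B(2)$ and equals $|\xi|^{1/2}$ outside $B(3)$.
\item $w_k'(\xi)=ar_k\,\psi(|\xi|/\Lambda r_k)$, where $\psi$ increases from $0$ on $[0,\frac12]$ to $1$ on $[1,\infty)$.
\item $w_k''=ar_k\psi_k$, where $0\le\psi_k\le1$ equals one on
\[
Y_k=(Y-\eta)\cap\{|\xi|\le\Lambda r_k,\ |\xi\cdot e|\ge r_k\},
\]
is supported in $Y_k+B(\theta r_k)$, and satisfies $|D^j\psi_k|\le C_n(\theta r_k)^{-j}$ for $j\le3$.
\end{itemize}
The functions $w_k''$ are supported in the disjoint annuli $r_k/2\le|\xi|\le2\Lambda r_k$. Since $a\Lambda^2\theta^{-3}=1$, the derivative bounds of Theorem~\ref{th:cohen} hold with a dimensional constant.

We check \eqref{eq:growth}. Each $w_k'$ contributes at most $Ca/\Lambda$. A line through the origin that meets $\supp w_k''$ has a direction $v$ with $|v\cdot e|\ge1/(4\Lambda)$, and hence $|v\cdot e_k|\ge1/(8\Lambda)$. By \eqref{eq:sparse}, it meets the support in a set of length at most
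\[
16\Lambda^2\omega(\theta/2\Lambda)\,r_k\le16r_k/\Lambda .
\]
Thus $w_k''$ contributes at most $C\int_{r_k/4}^\infty ar_k^2\Lambda^{-1}r^{-3}\,dr\le Ca/\Lambda$. As $Na\le2\Lambda$, the total is bounded by a dimensional constant.

Let $\mathsf G_\eta$ be the function given by Theorem~\ref{th:cohen}. Then $|\mathsf G_\eta(\xi)|\le C_n\langle\xi\rangle^{-n}$ everywhere. If $\xi\in Y-\eta$ and $|\xi\cdot e|\ge r_k$, then either $w_k'(\xi)$ or $w_k''(\xi)$ equals $ar_k$. Hence
\begin{equation}\label{eq:decay}
|\mathsf G_\eta(\xi)|\le C_n\langle\xi\rangle^{-n}e^{-\alpha r_k}\qquad\text{for }\xi\in Y-\eta,\ |\xi\cdot e|\ge r_k .
\end{equation}

\emph{Summation.} Let $\eta$ range over a fixed $c_1$-dense lattice. Put
\[
f_\eta=\mathsf G_\eta(D)(e^{-i\eta\cdot x}f),\qquad\mathsf N_\eta=C_n\|\langle D-\eta\rangle^{-n}f\|_{L^2}.
\]
By Plancherel's theorem, $\|f\|^2\le4\sum\|f_\eta\|^2$ and $\sum\mathsf N_\eta^2\le C_n\|f\|^2$. The convolution kernel of $\mathsf G_\eta(D)$ is supported in $B(1)$. So for every measurable set $W$,
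\begin{equation}\label{eq:bessel}
\sum_\eta\|f_\eta\|^2_{L^2(W)}\le C_n\|f\|^2_{L^2(W+B(1))}.
\end{equation}

Let $H_j=\{x:x+B(j)\subset H\}$ for $j=1,2$, and define $\Phi(t)=f_\eta(\cdot-te)|_{H_2}\in L^2(H_2)$. Define $\Phi_k$ in the same way after cutting off $\hat f_\eta$ to $|\xi\cdot e|\le r_k$. Then $\|\Phi(t)\|\le\|f_\eta\|_{L^2(H_1)}$ for $|t|\le1$. By \eqref{eq:decay}, Lemma~\ref{lem:beurling} applies to $\Phi$ divided by $\mathsf N_\eta+e^{\alpha r_*}\|f_\eta\|_{L^2(H_1)}$. It gives
\[
\|\Phi(t)\|\le e^{-\alpha r_0}\mathsf N_\eta+e^{\alpha r_*}\|f_\eta\|_{L^2(H_1)}\qquad\text{for }|t|\le\ell+1 .
\]
If $x\notin Z$, then $x+te\in H_2$ for all $t$ in a subinterval of $[-1,\ell+1]$ of length two. Therefore
\[
\|f_\eta\|^2_{L^2(\R^n\setminus Z)}\le\int_{-1}^{\ell+1}\|\Phi(t)\|^2\,dt .
\]
Summing over $\eta$ and using \eqref{eq:bessel}, we obtain
\[
\|f\|^2\le C_n\|f\|^2_{L^2(Z+B(1))}+C_n(\ell+2)\Big(e^{-2\alpha r_0}\|f\|^2+e^{2\alpha r_*}\|f\|^2_{L^2(H)}\Big).
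\]
For large $r_0$, the term containing $e^{-2\alpha r_0}$ is absorbed into the left side. \qed

\subsection{Uncertainty principle on a pair of spheres}
Fix $\rho\in(\beta/2,1)$, and let $K$ be as in Lemma~\ref{lem:null}. Take a pair $x_0,y_0$ at distance $T\ge T_K$. Write $\gamma_p$ for the geodesics from $y_0$ and $\gamma_q^*$ for those from $x_0$. For $R\ge1$ and a constant $C_2\ge1$, put
\begin{equation}\label{eq:XY}
\begin{aligned}
X&=\{|p|\le\eps_0/2:\dist(\dot\gamma_p(T),K)\le C_2R^{-\rho}\},\\
Y&=\{|q|\le\eps_0/2:\dist(\dot\gamma^*_q(T),\iota K)\le C_2R^{-\rho}\}.
\end{aligned}
\end{equation}
For an invertible real matrix $\sM$, define the unitary operator
\[
\cF_\sM\psi(p)=(2\pi)^{-n/2}|\det\sM|^{1/2}\int e^{-i\langle\sM p,q\rangle}\psi(q)\,dq .
\]

\begin{Prop}\label{prop:fup}
As $R\to\infty$ we have $\|\one_X\cF_\sM\one_Y\|_{L^2\to L^2}\to0$, uniformly in $x_0,y_0$ and in all $\sM$ with $C_2^{-1}\le R\|\sM^{-1}\|\le C_2$.
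\end{Prop}

Only the smallest singular value of $\sM$ is constrained.

\begin{proof}
Let $f=\cF_\sM\one_Y\psi$, where $\|\psi\|\le1$. We choose a small $s>0$, then a large $N$, and finally let $R\to\infty$. Put $D_j(p)=\dist(\dot\gamma_p(T+j),K)$. Since $\rho>\beta/2$,
\begin{equation}\label{eq:near}
D_j(p)\le CC_2e^{\beta j}R^{-\rho}=o(1)\qquad\text{for }p\in X,\quad0\le j\le\tfrac12\log R+O(1).
\end{equation}
The same bound holds for $Y$ and $\iota K$.

\emph{Step 1: a level at which the holes carry little mass.} By Lemmas~\ref{lem:levels}(c) and~\ref{lem:null}, there is $\delta=\delta(K)>0$ with the following property. For $p\in X$, every segment in $\cE_k(p,\eps_1)$ of $|\cdot|_{p,k}$-length $\eps_1/4$ contains a point where $D_k\ge2\delta$. Define
\[
H_k=\{D_k\ge\delta\}\cap\bigcup_{p\in X}\cE_k(p,\eps_1).
\]
If $k'\ge k$, then Lemma~\ref{lem:levels} and \eqref{eq:near} give $D_k\le Ce^{-(k'-k)}+o(1)$ on $H_{k'}$. So for a suitable $k_1=k_1(\delta)$, the sets $H_k$ with $k=\frac12\log R+ik_1$, $1\le i\le N$, are disjoint. Fix one of these values of $k$ for which
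\begin{equation}\label{eq:pigeon}
\|f\|^2_{L^2(H_k)}\le1/N .
\end{equation}

\emph{Step 2: localization.} Let $s\le\eps_1/12$. Choose a maximal family of points $p_i\in X$ for which the ellipsoids $\cE_k(p_i,cs)$ are disjoint. If $c$ is small, Lemma~\ref{lem:levels}(b) shows that the ellipsoids $\cE_k(p_i,s)$ cover $X$. We claim that
\begin{equation}\label{eq:count}
\#\{i:p\in\cE_k(p_i,\sigma s)\}\le C\sigma^{3n}\qquad\text{for all }p\in\R^n,\ \sigma\ge1 .
\end{equation}
Suppose first that $k'=k-\log\sigma\ge0$. For each index $i$ being counted, $p\in\cE_{k'}(p_i,s)$, so $|\cdot|_{p_i,k'}\asymp|\cdot|_{p,k'}$. In the latter norm, the points $p_i$ lie within $Cs$ of $p$ and are $cs\sigma^{-\beta}$-separated. If $k'<0$, then in the Euclidean norm they lie within $C\sigma s$ of $p$ and are $cs\sigma^{-\beta}$-separated. In both cases a volume count gives \eqref{eq:count}.

Fix a Schwartz function $\chi$ with $\supp\hat\chi\subset B(1)$ and $|\chi|\ge1$ on $B(1)$. Set $A_i=A_k(p_i)$ and $\chi_i(p)=\chi(A_i(p-p_i)/s)$. By \eqref{eq:count} and the rapid decay of $\chi$,
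\begin{equation}\label{eq:chi}
\sum_i|\chi_i|^2\le C,\qquad\sum_i|\chi_i|^2\,\one_{\R^n\setminus\cE_k(p_i,\eps_1/4)}\le Cs .
\end{equation}

We will apply Theorem~\ref{th:up} to $\chi_if$ in the variable $x=A_i(p-p_i)/\delta'$, where $\delta'=\min(s,c\delta)$. Take
\[
H=H_k,\qquad Z=\R^n\setminus\cE_k(p_i,\eps_1/2),\qquad\ell=\eps_1/(4\delta').
\]
The hypothesis on segments holds by the choice of $\delta$ and by Lemma~\ref{lem:levels}(b). The Fourier transform of $\chi_if$ in the variable $x$ is supported in $\mathsf LY+\overline{B(1)}$, where $\mathsf L=-\delta'(A_i^{\top})^{-1}\sM^\top$. By Lemma~\ref{lem:levels}(a), with constants that may depend on $K,C_2,s,N$,
\begin{equation}\label{eq:L}
cR^{-1/2}\le\|\mathsf L^{-1}\|\le CR^{\beta/2-1}=o(1).
\end{equation}

\emph{Step 3: the spectrum is sparse.} We show that $\mathsf LY+\overline{B(1)}$ is $\omega$-sparse up to any fixed scale $r_*$ once $R$ is large. Here $\omega(\theta)=C\omega_K(C\theta)$, with $C$ depending only on $(M,g)$.

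Consider a ball $B$ with center $\eta$ and radius $r\in[1,r_*]$. We may assume that $|\mathsf Lq_1-\eta|\le3r$ for some $q_1\in Y$, since otherwise the left side of \eqref{eq:sparse} vanishes. Let $A_j^*(q_1)$ be the matrices of Lemma~\ref{lem:levels} for the geodesics $\gamma_q^*$. By \eqref{eq:L} and Lemma~\ref{lem:levels}(a), there is a real number $j$ with
\[
6r\,\|A_j^*(q_1)\mathsf L^{-1}\|=\eps_1,\qquad0\le j\le\tfrac12\log R+O(1).
\]
Let $e$ be a top right singular vector of $A_j^*(q_1)\mathsf L^{-1}$. The map $\xi\mapsto\dot\gamma^*_{\mathsf L^{-1}\xi}(T+j)$ is $C/r$-Lipschitz on $\eta+B(3r)$. It sends a chord of $B$ with direction $v$ to an arc of a circle, of length at most one, with speed at least $c|v\cdot e|/r$.

Let $\theta\ge1/r$. A point of $B$ within $1+\theta r\le2\theta r$ of $\mathsf LY$ is sent to a point within $C\theta+o(1)$ of $\iota K$, by \eqref{eq:near}. Since $\theta\ge1/r_*$, this distance is at most $2C\theta$ for large $R$. Lemma~\ref{lem:null} now gives \eqref{eq:sparse}.

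\emph{Step 4: conclusion.} Apply Theorem~\ref{th:up} to each $\chi_if$ and sum over $i$. By \eqref{eq:pigeon} and \eqref{eq:chi},
\[
\|f\|^2_{L^2(X)}\le\sum_i\|\chi_if\|^2\le\frac{C_{K,s}}{N}+Cs
\]
for all large $R$. The last constant does not depend on $s$, because $C_0$ does not depend on $\ell$. The right side is as small as we wish if $s$ is small and then $N$ is large.
\end{proof}

\section{Proof of Theorem~\ref{th:main}: concentration requires a horocycle}\label{sec:main}

Throughout this section $R$ is a large fixed number, and $h$ is small in terms of $R$. Constants do not depend on $R$ unless indicated. Fix radii $\eps_3\ll\eps_2\ll\eps_0$ that are much smaller than the injectivity radius. Take a $\Gamma$-invariant, locally finite partition of unity $\{\theta_i\}$ on $\tM$, where $\theta_i$ is supported in the ball of radius $\eps_3$ about a point $x_i$.

We consider $\Gamma$-invariant smooth amplitudes $b$ on $\tM\times\tM$ that are supported in the \emph{Ehrenfest shell}
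\begin{equation}\label{eq:shell}
Rh\,\|S(x,y)\|\asymp1 .
\end{equation}
On this shell, $c\log(1/Rh)\le d(x,y)\le\log(1/h)+C$. Lifting functions from $M$ to $\tM$, define an operator on $L^2(M)$ by
\[
\cT[b]f(x)=h^{-n/2}\int_{\tM}e^{id(x,y)/h}\,\Theta(x,y)^{-1/2}\,b(x,y)\,f(y)\,dy .
\]

\subsection{Eigenfunctions are reproduced from the shell}

\begin{Lemma}\label{lem:reproduce}
There is an amplitude $b_0$ supported in the shell, with derivatives bounded independently of $R$ and $h$, such that $\varphi_\lambda=\cT[b_0]\varphi_\lambda+O_{L^2}(h)$.
\end{Lemma}

\begin{proof}
Let $P_h=-h^2\Delta_y-1$, and let $r=d(x,y)$. In polar coordinates about $x$,
\[
P_h\big(e^{ir/h}\Theta^{-1/2}w\big)=e^{ir/h}\Theta^{-1/2}\big(-2ih\,\partial_rw-h^2\mathcal Dw\big),\qquad\mathcal D=\Theta^{1/2}\Delta_y\Theta^{-1/2}.
\]
By Proposition~\ref{prop:normal}, the coefficients of $\mathcal D$ have bounded derivatives away from the diagonal. Lift the amplitude $a_0$ of Lemma~\ref{lem:sogge} to a neighborhood of the diagonal of $\tM\times\tM$. Define functions $w_k$, vanishing near $r=0$, by
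\[
-2i\,\partial_rw_0=\Theta^{1/2}a_0,\qquad-2i\,\partial_rw_k=\mathcal Dw_{k-1}.
\]
These are integrals along $[x,y]$. By Lemma~\ref{lem:smooth} and induction, $|\partial^\alpha w_k|\le C_{\alpha k}(1+r)^k$. Put $W=h^{-1}e^{ir/h}\Theta^{-1/2}\sum_{k<N}h^kw_k$. Then
\[
P_hW=e^{ir/h}a_0+O\big(h^N(1+r)^N\big).
\]

Now define the cutoff
\[
\kappa(x,y)=\sum_{i,j}\theta_i(x)\,\theta_j(y)\,\one\{Rh\,\|S(x_i,x_j)\|\le1\}.
\]
It is $\Gamma$-invariant and has bounded derivatives. It equals one on $\supp a_0$ and vanishes for $r\ge\log(1/h)+C$. By Proposition~\ref{prop:normal}, its gradient is supported in the shell.

Since $P_h\varphi_\lambda=0$, we have $\int P_h(\kappa W)\varphi_\lambda\,dy=0$. The support of $\kappa(x,\cdot)$ has volume $O(h^{-C})$. For large $N$, Lemma~\ref{lem:sogge} therefore gives
\[
\varphi_\lambda(x)=-h^{-n/2}\int\big([P_h,\kappa]W\big)\varphi_\lambda\,dy+O_{L^2}(h).
\]
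The integral is $\cT[b_0]\varphi_\lambda$, where $b_0$ is supported in $\supp\nabla\kappa$ and $b_0=2iw_0\,\partial_r\kappa+O(h\log^N(1/h))$ in every $C^k$.
\end{proof}

\subsection{Almost orthogonality of the branches}
Write $\cT[b]=\sum_\nu\cT_\nu[b]$. Here $\nu=(x_i,x_j)$ runs over pairs modulo $\Gamma$, and $\cT_\nu[b]$ has the amplitude $\theta_i(x)\theta_j(y)b(x,y)$. There are $O(h^{-C})$ nonzero terms.

Denote one such pair by $(x_0,y_0)$, and set $\sM=S(x_0,y_0)^{-1}/h$. Then $R\|\sM^{-1}\|\asymp1$. By Proposition~\ref{prop:normal}, the kernel of $\cT_\nu[b]$ in the linearizing charts is
\begin{equation}\label{eq:kernel}
e^{i(T+t+t')/h}\,|\det\sM|^{1/2}\,e^{-i\langle\sM p,q\rangle}\,\tilde b(t,p,t',q).
\end{equation}
The function $\tilde b$ is the product of $b$, the cutoffs, a Jacobian, the factor $(\Theta(x_0,y_0)/\Theta)^{1/2}$, and $e^{iE/h}$. The last factor has bounded derivatives, because
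\[
h^{-1}|\partial^\alpha E|\le C_\alpha R\,e^{-(\beta'-\beta)T}\to0\qquad\text{as }h\to0 .
\]
Expand $\tilde b$ in a Fourier series in all $2m$ variables. Each term acts as $\cF_\sM$ in $q$, up to modulations, followed by an integration in $t'$ over a bounded interval. Let $X',Y'\subset\R^n$ be measurable. Modulations commute with $\one_{X'}$ and $\one_{Y'}$, so
\begin{equation}\label{eq:branch}
\big\|\one_{X'}(p)\,\cT_\nu[b]\,\one_{Y'}(q)\big\|\le C\,\|b\|_{C^{2m+1}}\,\|\one_{X'}\cF_\sM\one_{Y'}\| .
\end{equation}
In particular, $\|\cT_\nu[b]\|\le C\|b\|_{C^{2m+1}}$.

\begin{Lemma}\label{lem:cotlar}
Suppose that $b$ is supported in the shell and that $|\partial^\alpha b|\le C_\alpha R^{\rho|\alpha|}$. Then, for small $h$,
\[
\|\cT[b]\|\le C\Big(\sup_\nu\|\cT_\nu[b]\|+R^{-1}\Big),
\]
where $C$ depends only on $(M,g)$, $\rho$ and finitely many $C_\alpha$.
\end{Lemma}

\begin{proof}
By the Cotlar--Stein lemma, it suffices to bound $\sum_{\nu'}\|\cT_\nu^*\cT_{\nu'}\|^{1/2}$ and $\sum_{\nu'}\|\cT_\nu\cT_{\nu'}^*\|^{1/2}$. The two sums are exchanged by swapping $x$ and $y$, so we treat the first. For a nonzero term we may choose representatives $\nu=(x_0,y_0)$ and $\nu'=(x_0',y_0')$ with $d(x_0,x_0')\le2\eps_3$. The kernel of $\cT_\nu^*\cT_{\nu'}$ is an integral in $x$ with phase $\Psi/h$, where
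\[
\Psi=d(x,y')-d(x,y).
\]

Let $\gamma$ and $\gamma'$ be the geodesics from $x_0$ to $y_0$ and to $y_0'$, with lengths $T$ and $T'$. Let $T_1$ be the first time at which they are $\eps_2$ apart. If there is no such time, let $T_1=\min(T,T')$.

If $T_1\le T_0$, then $|\nabla_x\Psi|\ge c$ on the support of the amplitude. These terms are $O(h^\infty)$, and so is their contribution to the sum.

Suppose that $T_1>T_0$. Put $y_1=\gamma(T_1)$, $S_1=S(x_0,y_1)$, $s=T-T_1$ and $s'=T'-T_1$. Both pairs lie in the shell. By \eqref{eq:rauch} and Proposition~\ref{prop:normal},
\begin{equation}\label{eq:S1}
h\|S_1\|\le CR^{-1}e^{-s},\qquad s'\le\beta s+C,\qquad s\le\beta s'+C .
\end{equation}
In particular $d(y_0,y_0')\le Cs+C$, so at most $Ce^{Ck}$ indices $\nu'$ have $s\le k$. For a fixed $s_0$, the indices with $s\le s_0$ thus contribute at most $C\sup_\nu\|\cT_\nu\|$. Choose $s_0$ so that $s>s_0$ implies $s,s'\ge1$.

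Let $s>s_0$. We use Proposition~\ref{prop:normal} for the pair $(x_0,y_1)$. Let $w=w(x,y)$ be the point of $[x,y]$ at distance $T_1$ from $x$, and let $w'=w(x,y')$. By convexity of the distance function, $w$ lies within $C\eps_3$ of $y_1$, and $w'$ lies within $C\eps_3$ of $\gamma'(T_1)$. Since $\eps_3\ll\eps_2$, there is a constant unit vector $e$ such that
\[
\langle e,q(w)-q(w')\rangle\ge c\eps_2
\]
on the support of the amplitude. Let $V=\langle S_1e,\partial_p\rangle$. The differential of $d(\cdot,y)$ at $x$ equals that of $d(\cdot,w)$ with $w$ held fixed. So \eqref{eq:normal} gives
\[
V\Psi=\langle e,q(w)-q(w')\rangle+(VE)(x,w')-(VE)(x,w).
\]
We have $|\partial^\alpha VE|\le C_\alpha e^{-(\beta'-\beta)T_1}$. After enlarging $T_0$ once and for all, $V\Psi\ge c\eps_2/2$. By Lemma~\ref{lem:smooth}, $V\Psi$ has bounded derivatives in $(x,y,y')$.

Integrate by parts $N$ times using the operator $h(iV\Psi)^{-1}V$. By \eqref{eq:S1}, each step gains a factor $Ch\|S_1\|R^\rho\le CR^{\rho-1}e^{-s}$. After removing the constant normalizing factors, the new amplitude has $C^{3m+1}$ norm at most
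\[
C_NR^{3m+1}(R^{\rho-1}e^{-s})^N .
\]
Expand it in a Fourier series in $(x,y,y')$. Each term is a composition of two operators of the form \eqref{eq:kernel}, one of them an adjoint, and both are bounded. Thus
\[
\|\cT_\nu^*\cT_{\nu'}\|\le C_NR^{3m+1}(R^{\rho-1}e^{-s})^N .
\]
Since $\rho<1$, the square roots of these bounds sum to at most $CR^{-1}$ when $N$ is large.
\end{proof}

\subsection{Conclusion of the proof}
Let $\cT=\cT[b_0]$. By \eqref{eq:branch} and Lemma~\ref{lem:cotlar}, $\|\cT\|\le C_3$, where $C_3$ depends only on $(M,g)$.

Let $K$ be as in Theorem~\ref{th:main}. Choose $a\in C_c^\infty(T^*M;[0,1])$ equal to one within distance $R^{-\rho}$ of $K$, supported within distance $2R^{-\rho}$ of $K$, and satisfying $|\partial^\alpha a|\le C_\alpha R^{\rho|\alpha|}$. This symbol does not depend on $h$. Put $\mathsf A=\Op_h(a)$.

The phases $d(x,y)$ have uniformly bounded derivatives. The usual expansion for a pseudodifferential operator applied to a WKB function therefore holds uniformly on each branch, in both variables. It gives
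\[
\mathsf A\cT\mathsf A=\cT[b^\sharp]+h\,\cT[b_1]+O(h),\qquad b^\sharp=a(x,\nabla_xd)\,b_0\,a(y,-\nabla_yd).
\]
Here $b_1$ is supported in the shell and has derivatives bounded in terms of $R$. We have carried the expansion far enough that the remainders can be summed over the $O(h^{-C})$ branches. By \eqref{eq:branch} and Lemma~\ref{lem:cotlar}, $h\|\cT[b_1]\|\to0$ as $h\to0$.

Consider the branch $\nu=(x_0,y_0)$. By \eqref{eq:normal}, as $h\to0$,
\[
b^\sharp=a(x,\nabla_xd(x,y_0))\;b_0\;a(y,-\nabla_yd(x_0,y))+o(1)
\]
in every $C^k$, uniformly in $\nu$. The first factor vanishes unless $p\in X$, and the last vanishes unless $q\in Y$. Here $X$ and $Y$ are the sets \eqref{eq:XY}, with $C_2$ depending only on $(M,g)$. Both factors are multiplication operators of norm at most one. Applying \eqref{eq:branch} to $b_0$, we obtain
\[
\|\cT_\nu[b^\sharp]\|\le C\|\one_X\cF_\sM\one_Y\|+o(1).
\]
The amplitude $b^\sharp$ satisfies the hypothesis of Lemma~\ref{lem:cotlar}. By that lemma and Proposition~\ref{prop:fup}, we can fix $R$, depending on $K$, so large that
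\[
\limsup_{h\to0}\|\mathsf A\cT\mathsf A\|\le\tfrac12 .
\]

By Lemma~\ref{lem:reproduce},
\[
\varphi_\lambda=\mathsf A\cT\mathsf A\varphi_\lambda+\mathsf A\cT(1-\mathsf A)\varphi_\lambda+(1-\mathsf A)\varphi_\lambda+O_{L^2}(h).
\]
Take norms and pass to the limit along a sequence defining $\mu$. Since $\|\mathsf A\|\le1+o(1)$,
\[
1\le\tfrac12+(C_3+1)\Big(\int(1-a)^2\,d\mu\Big)^{1/2}.
\]
Let $V$ be the open $R^{-\rho}$-neighborhood of $K$ in $SM$. Then
\[
\mu(SM\setminus V)\ge c_0:=\frac1{4(C_3+1)^2},
\]
and $c_0$ does not depend on $K$. Finally, $\supp\mu$ is compact, invariant and of full measure, so it must contain a horocycle. \qed

\section{Proofs of the lower bounds}\label{sec:apps}

\subsection{Proof of Corollary~\ref{cor:U}: phase space sets}
The set $K=SM\setminus\bigcup_tG^tU$ is compact and invariant, and it contains no horocycle. Let $V$ be given by Theorem~\ref{th:main}. The compact set $SM\setminus V$ is covered by finitely many translates $G^{t_1}U,\dots,G^{t_N}U$. By invariance of $\mu$, we get $\mu(U)\ge c_0/N$. \qed

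For an open set $\Omega\subset M$, let $K_\Omega$ be the set of unit vectors whose geodesics never meet $\Omega$. It is invariant under $G^t$ and $\iota$. We note that
\begin{equation}\label{eq:criterion}
\text{if $K_\Omega$ contains no horocycle, then \eqref{eq:control} holds.}
\end{equation}
Indeed, suppose that $\|\varphi_\lambda\|_{L^2(\Omega)}\to0$ along a sequence. If $\lambda$ is unbounded, we obtain a semiclassical measure with $\mu(\pi^{-1}\Omega)=0$, contrary to Corollary~\ref{cor:U}. If $\lambda$ is bounded, we obtain a normalized eigenfunction that vanishes on $\Omega$, contrary to unique continuation.

\subsection{Proof of Theorem~\ref{th:skeleton}: the codimension two skeleton}
Suppose that $K_\Omega$ contains a horocycle $c$. After applying $\iota$ if necessary, $c$ is a limit of circles. Lift it to $S\tM$ and set
\[
F(s,t)=\pi(G^tc(s)).
\]
The surface $F$ lies over $M\setminus\Omega$. By Lemma~\ref{lem:chart} the curve $\pi\circ c$ is not constant, so we may fix $s_1>0$ with $F(s_1,0)\ne F(0,0)$.

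On the approximating circles, $t$ is the distance from the center up to an additive constant. Passing to the limit gives $d(F(s,t),F(s',t'))\ge|t-t'|$. Comparison with the hyperbolic plane shows that $d(F(0,t),F(s_1,t))\to\infty$ as $t\to\infty$. Combining the two facts,
\[
d(F(0,t),F(s_1,t'))\ge\tfrac12\,d(F(0,t),F(s_1,t)).
\]
Hence for every $D>0$ there is a rectangle $\mathcal Q=[0,s_1]\times[t_1,t_2]$ such that the images under $F$ of any two opposite sides are more than $2D$ apart.

Lift the deformation of $M\setminus\Omega$ into the graph. Since $M\setminus\Omega$ is compact, the lifted deformation moves points by at most some distance $D$. Choose $\mathcal Q$ for this $D$. We obtain a continuous map $F'$ from $\mathcal Q$ to a locally finite graph in $\tM$, with $d(F,F')\le D$. No fiber of $F'$ meets two opposite sides of $\mathcal Q$.

Pull back a sufficiently fine open cover of the graph of multiplicity two. This gives an open cover of $\mathcal Q$ of multiplicity two in which no member meets two opposite sides. That contradicts Lebesgue's covering theorem. So $K_\Omega$ contains no horocycle, and \eqref{eq:criterion} applies.

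The last assertion of the theorem holds because the complement of the $(m-2)$-skeleton of a triangulation deformation retracts onto the dual graph. \qed

\subsection{Proof of Theorem~\ref{th:perturb}: metrics close to a hyperbolic one}\label{sec:perturb}
Suppose that the theorem fails for a sequence $g_j\to g_0$ in $C^\infty$. After rescaling by factors tending to one, we may assume that \eqref{eq:pinch} holds for all $g_j$ with $\beta=3/2$. By \eqref{eq:criterion}, each $g_j$ has a horocycle $c_j$ whose flow orbit avoids $\pi^{-1}\Omega$. We may take $c_j$ to be a limit of circles.

For each $t$, the image of $c_j$ under the time $-t$ geodesic flow of $g_j$ is again a horocycle, after reparametrization. The bounds of Lemma~\ref{lem:chart} are uniform in $j$. So all these curves, parametrized by length, have uniformly bounded derivatives of every order. Pass to a smooth limit $c$ of the $c_j$.

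The curve $c$ has unit speed, and its flow orbit for $g_0$ avoids $\pi^{-1}\Omega$. The curves $G^{-t}c$ have speed at most $e^{-t}$ for $t\ge0$, so $c$ lies in a strong unstable manifold of $g_0$. They also have uniformly bounded curvature. For $g_0$ the horospheres are flat, and $G^{-t}$ acts on them as a homothety with ratio $e^{-t}$. It therefore multiplies the curvature of $c$ within the horosphere by $e^t$. That curvature must vanish, so $c$ is a straight line in a horosphere, that is, a classical horocycle. With $g_j=g_0$, the same argument identifies the horocycles of Definition~\ref{def:horo} in constant curvature.

By \cite[Theorem~1.2]{KM}, which rests on Ratner's theorem, the closure of the flow orbit of a classical horocycle is the unit sphere bundle of a closed immersed totally geodesic submanifold of dimension at least two. By hypothesis this submanifold is $M$. The flow orbit of $c$ is thus dense, and it cannot avoid $\pi^{-1}\Omega$. \qed

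\end{document}
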